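\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Out}{\operatorname{Out}}
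\newcommand{\an}{\mathrm{an}}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\begin{document}

\title{Property (T) for $\III_1$ factors via modular bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The modular flow prevents a type $\III_1$ factor from having property (T). We show that it can be the only obstruction. For $n\geq4$ and every lattice $\Gamma<\PSL_n(\R)$, the trivial bimodule of $L^\infty(\R P^{n-1})\rtimes\Gamma$ is isolated modulo the modular flow. For factors with this \emph{modular property (T)} we prove type $\III$ forms of Connes' countability theorem, of the transfer of spectral gap to larger algebras, and of Peterson's theorem on ultrapowers of free group factors. In particular, $L^\infty(\R P^{n-1})\rtimes\PSL_n(\Z)$ is a full QWEP $\III_1$ factor that is not elementarily equivalent to any free Araki--Woods factor.
\end{abstract}

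\maketitle

\section{Introduction}

Property (T) has been a basic source of rigidity for $\II_1$ factors since the work of Connes \cite{Con80} and Connes--Jones \cite{CJ85}. It is also central to the study of full factors up to \emph{elementary equivalence}, that is, up to isomorphism of ultrapowers. In the exotic factors of \cite{CIKE23,GKP25}, a property (T) subfactor keeps an inductive limit full, and this transfer of spectral gap in fact characterizes property (T) \cite{Tan23}. More recently, Peterson \cite{Pet26} proved that no property (T) factor is elementarily equivalent to a free group factor.

These results have no direct counterpart for a factor $M$ of type $\III_1$. Twisting the right action on $L^2(M)$ by the modular automorphism $\sigma_t^\varphi$ gives an irreducible bimodule $L^2(M)_t$. These bimodules are pairwise inequivalent and converge to the trivial one as $t\to0$, so $M$ never has property (T). Gao, Jekel, Kunnawalkam Elayavalli and Patchell \cite{GJKP26} point to the lack of a satisfactory substitute, and they use weakly coarse bimodules instead to construct full $\III_1$ factors with handles. They conjecture that the result is not elementarily equivalent to a free Araki--Woods factor.

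There are now continuum many known theories of non-full $\III_1$ factors, and infinitely many of full ones \cite{Aru26}; see also \cite{GH22}. The full examples in \cite{Aru26} are separated by their universal theories. This rests on the failure of Connes embeddability and cannot distinguish two factors with the QWEP.

In this paper we find $\III_1$ factors whose trivial bimodule can be deformed \emph{only} along the modular flow. Call a direct integral $\int^\oplus L^2(M)_t\,d\mu(t)$ a \emph{modular bimodule}. We say that $M$ has \emph{modular property (T)} if every vector, in any bimodule, whose coefficients are close to those of $\varphi^{1/2}\in L^2(M)$ is close to the canonical vector of a modular sub-bimodule (Definition \ref{def: T}). For $\II_1$ factors this is the usual property (T).

\begin{main}\label{main: examples}
Let $n\geq4$ and let $\Gamma<\PSL_n(\R)$ be a lattice. Then the $\III_1$ factor $L^\infty(\R P^{n-1})\rtimes\Gamma$ has modular property (T). For $\Gamma=\PSL_n(\Z)$, it also has the QWEP.
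\end{main}

The next two theorems recover, in type $\III_1$, the consequences of property (T) recalled above.

\begin{main}\label{main: gap}
Let $M$ be a separable $\III_1$ factor with modular property (T).
\begin{enumerate}[(1)]
\item $M$ is full, and the modular flow is a homeomorphism of $\R$ onto an open subgroup of countable index in $\Out(M)$. The continuous core of $M$ is full.
\item Let $M\subset Q$ be an inclusion with expectation, with $Q$ separable. Suppose that $L^2(Q)\ominus L^2(M)$ contains no modular $M$-bimodule, or is weakly coarse. Then the inclusion has spectral gap and $Q$ is a full factor.
\end{enumerate}
\end{main}

\begin{main}\label{main: ee}
Let $M\subset Q$ be as in Theorem \ref{main: gap}(2); for instance, $Q=M$. Then $Q$ is not elementarily equivalent to any free Araki--Woods factor of type $\III_1$.
\end{main}

Free Araki--Woods factors have the QWEP \cite{PS02}, and type $\III_1$ is an elementary property. We thus obtain a concrete example for which Connes embeddability plays no role.

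\begin{mcor}\label{main: cor}
For $n\geq4$, $L^\infty(\R P^{n-1})\rtimes\PSL_n(\Z)$ is a full QWEP $\III_1$ factor that is not elementarily equivalent to any free Araki--Woods factor.
\end{mcor}

Theorem \ref{main: ee} also gives the conjecture of \cite{GJKP26} when the handle construction starts from a factor with modular property (T). We do not settle it for an arbitrary starting factor; see \S\ref{sec: handles}.

To prove Theorem \ref{main: examples}, we induce a bimodule to a representation of the stabilizer of a line in $\PSL_n(\R)$. This group is an extension of $\R$ by the stabilizer $L$ of a vector, and $L$ has property (T). We show that $L$-invariant vectors produce modular bimodules, with the remaining copy of $\R$ accounting for the modular parameter. The closest precedent is the theorem of Popa and Vaes \cite{PV11} that the linear action of a lattice on $\R^n$, $n\geq4$, has property (T) in Zimmer's sense. We use the same duality between $\Gamma\curvearrowright G/L$ and $L\curvearrowright\Gamma\backslash G$. Zimmer's property concerns cocycle representations. To reach arbitrary bimodules we add an invariant measure argument in the spirit of Ioana and Shalom \cite{IS13}. Fullness of related crossed products was studied in \cite{Oza16}, and a $\III_1$ factor with smallest possible outer automorphism group was constructed in \cite{Cha23}.

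The proof of Theorem \ref{main: ee} borrows Peterson's idea \cite{Pet26} of propagating local rigidity along a malleable deformation by connectedness. Two further steps are needed. First, we show that spectral gap reduces a modular bimodule to a unitary conjugacy twisted by a single modular automorphism. Second, we show that the resulting conjugacy between two free copies is never unique, which contradicts spectral gap. The second step replaces the quantitative form of Connes' theorem on injective factors used in \cite{Pet26}.

\section{Preliminaries}

We assume familiarity with modular theory and with bimodules. States denoted $\varphi$ or $\psi$ are faithful and normal. ``Separable'' refers to the predual, and free Araki--Woods factors \cite{Shl97} are taken to be separable.

\subsection{Standard forms}
We use Haagerup's notation $L^1(M)=M_*$ and $L^2(M)$. Thus $\varphi^{1/2}$ is the cyclic vector of $\varphi$, and $\xi\xi^*$ is the functional $x\mapsto\ip{x\xi,\xi}$. We write $\|x\|_\varphi=\|x\varphi^{1/2}\|$, $M_\varphi$ for the centralizer, and $M_\an$ for the algebra of entire elements of $\sigma=\sigma^\varphi$. For $x\in M_\an$,
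\[
x\varphi^{1/2}=\varphi^{1/2}\sigma_{i/2}(x),\qquad x\varphi=\varphi\sigma_i(x).
\]
An \emph{embedding} $\iota\colon(M,\varphi)\to(P,\psi)$ is a unital normal $*$-homomorphism that preserves the states and intertwines the modular groups. It identifies $L^2(M)$ with a sub-bimodule of $L^2(P)$ and $\varphi^{1/2}$ with $\psi^{1/2}$. An inclusion with faithful normal expectation $E$ is an embedding for $\psi=\varphi\circ E$. Given two embeddings, ${}_{\iota_1}L^2(P)_{\iota_2}$ is the $M$-bimodule with action $\iota_1(x)\xi\iota_2(y)$.

\subsection{Ultrapowers}\label{sec: ultra}
Let $(P^\cU,\psi^\cU)$ denote the Ocneanu ultrapower. We use the following facts. The first two are from \cite{Ray02,AH14}. For the others, see \cite{GH22} and \cite[\S1.1]{Aru26}.
\begin{enumerate}[(U1)]
\item The modular group of an Ocneanu ultraproduct acts coordinatewise. A family of embeddings $(P,\psi)\to(P',\psi')$ induces an embedding of the ultrapowers.
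\item The Hilbert space ultrapower $L^2(P)_\cU$ is the standard form of the Groh--Raynaud ultrapower $\widehat P$, whose predual is $(P_*)_\cU$. The square root of a state $(\omega_k)$ is $(\omega_k^{1/2})$. Moreover $L^2(P^\cU)\subset L^2(P)_\cU$, with coordinatewise left and right actions.
\item Let $S_1(P)$ be the set of contractions $w$ such that $\|xw\|_\psi\leq\|x\|_\psi$ and $\|xw^*\|_\psi\leq\|x\|_\psi$ for all $x$. It contains the unitaries of $P_\psi$. The set $S_1(P^\cU)$ consists exactly of the classes of families in $S_1(P)$.
\item Ocneanu ultrapowers are the ultrapowers of a continuous first-order language. Being a $\III_1$ factor is an elementary property, and the theory of a $\III_1$ factor does not depend on the state. Hence, if a separable $Q$ is elementarily equivalent to a $\III_1$ factor $N$, then for any choice of states there is an elementary embedding $Q\to N^\cU$, where $\cU$ is a free ultrafilter on $\N$.
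\item An embedding $P\to P'$ is \emph{existential} if the diagonal embedding of $P$ into some ultrapower $P^\cV$ extends to an embedding of $P'$. Elementary embeddings are existential. So are compositions and ultrapowers of existential embeddings.
\end{enumerate}

\subsection{Modular property (T) and spectral gap}
For a probability measure $\mu$ on $\R$, the \emph{modular bimodule} $L^2_\mu(M)$ is $L^2(\R,\mu;L^2(M))$ with
\[
(x\cdot\eta\cdot y)(t)=x\,\eta(t)\,\sigma_t(y).
\]
A \emph{modular vector} in an $M$-bimodule $\cH$ is the image of the constant function $\varphi^{1/2}$ under a bimodule isometry $L^2_\mu(M)\to\cH$, for some $\mu$.

Let $F\subset M$ be a finite set containing $1$, and let $\delta>0$. A vector $\xi\in\cH$ is \emph{$(F,\delta)$-trivial} if
\[
|\ip{x\xi y,\xi}-\ip{x\varphi^{1/2}y,\varphi^{1/2}}|<\delta\qquad(x,y\in F).
\]
A net of vectors is \emph{almost trivial} if it is eventually $(F,\delta)$-trivial for each $(F,\delta)$.

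\begin{defn}\label{def: T}
The pair $(M,\varphi)$ has \emph{modular property (T)} if for every $\varepsilon>0$ there is $(F,\delta)$ such that every $(F,\delta)$-trivial vector in every $M$-bimodule is within $\varepsilon$ of a modular vector. A factor $M$ has modular property (T) if $(M,\varphi)$ has it for some $\varphi$.
\end{defn}

If $M$ is a $\II_1$ factor and $\varphi$ is its trace, the modular vectors are the central unit vectors, and we recover property (T) \cite{CJ85}.

\begin{defn}
An embedding $\iota\colon(M,\varphi)\to(P,\psi)$ has \emph{spectral gap} if for every $\varepsilon>0$ there is $(F,\delta)$ such that every $(F,\delta)$-trivial vector in ${}_\iota L^2(P)_\iota$ is at distance at most $\varepsilon$ from $\C\psi^{1/2}$.
\end{defn}

\begin{lem}\label{lem: gap}
Suppose that $\iota\colon(M,\varphi)\to(P,\psi)$ has spectral gap.
\begin{enumerate}[(1)]
\item So do $\iota\circ\sigma_t$, for $t\in\R$, and $\beta\circ\iota$, for every existential embedding $\beta\colon P\to P'$. In particular, $\beta$ may be a $\psi$-preserving automorphism.
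\item We have $\iota(M)'\cap P=\C$. If $P$ is separable, then $P$ is a full factor.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The coefficients of $\varphi^{1/2}$ are $\sigma_t$-invariant, which gives the first claim. For the second, $L^2(P')\subset L^2(P)_\cV$ as $P$-bimodules, with the same distinguished vector. An $(F,\delta)$-trivial vector in $L^2(P)_\cV$ has $(F,\delta)$-trivial coordinates on a set in $\cV$. Hence the same pair $(F,\delta)$ works for $P'$.

(2) If $u\in\iota(M)'\cap P$ is unitary, then $u\psi^{1/2}$ has the same coefficients as $\psi^{1/2}$, so $u$ is scalar. Next, let $u_k$ be unitaries with $\lim_\cU\|u_k\omega-\omega u_k\|=0$ for all $\omega\in P_*$. Taking $\omega=\ip{\,\cdot\,\psi^{1/2}\iota(y),\psi^{1/2}}$ shows that $u_k\psi^{1/2}$ is almost trivial along $\cU$. Thus $(u_k)$ is asymptotically scalar. The asymptotic centralizer of $P$ is spanned by such sequences, so it is trivial and $P$ is full.
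\end{proof}

\begin{proof}[Proof of Theorem \ref{main: gap}]
(1) An irreducible bimodule that contains $L^2_\mu(M)$ equals it. Since $L^\infty(\mu)$ acts by bimodule maps, $\mu$ is then a point mass. In a $\III_1$ factor, $\sigma_t$ is inner only for $t=0$. It follows that the only modular vectors in $L^2(M)$ are the unimodular multiples of $\varphi^{1/2}$. So the identity embedding has spectral gap, and $M$ is full.

If $\theta\in\operatorname{Aut}(M)$ is close enough to the identity, then $\varphi^{1/2}$ is $(F,\delta)$-trivial in the irreducible bimodule $L^2(M)_\theta$. Hence $L^2(M)_\theta\cong L^2(M)_t$ for some $t$. This shows that the image of the modular flow is open in $\Out(M)$. Since $M$ is full, $\Out(M)$ is Polish \cite{Con74}. The image therefore has countable index, and the continuous bijective homomorphism from $\R$ onto it is a homeomorphism. For a full $\III_1$ factor, this last property is equivalent to fullness of the core \cite{Mar19}.

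(2) We first check that $L^2(Q)\ominus L^2(M)$ has no almost trivial net. Under the first hypothesis this is immediate from Definition \ref{def: T}. Under the second, such a net would make $L^2(M)$ weakly coarse, so $M$ would be injective. But the injective $\III_1$ factor is not full \cite{Haa87}.

Now let $\xi_j=\xi_j'+\xi_j''$ be an almost trivial net in $L^2(Q)$, with $\xi_j'\in L^2(M)$ and $\xi_j''\perp L^2(M)$. On $M\otimes_{\max}M^{\mathrm{op}}$, the vector functionals of $\xi_j'$ and $\xi_j''$ have a sum that converges to the state $\omega_0$ of $\varphi^{1/2}$. This state is pure, because $L^2(M)$ is irreducible. So each limit point of the functionals of $\xi_j''$ is $\lambda\omega_0$ for some $\lambda\geq0$, and the previous paragraph forces $\lambda=0$. Thus $\xi_j''\to0$ and $\xi_j'$ is almost trivial. By (1), the distance from $\xi_j$ to $\C\varphi^{1/2}$ tends to $0$. This proves spectral gap, and Lemma \ref{lem: gap} shows that $Q$ is a full factor.
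\end{proof}

\section{Bimodules over projective crossed products}

We fix notation for the factors in Theorem \ref{main: examples}.

\begin{notation}\label{not: setup}
Let $n\geq4$, let $G=\PSL_n(\R)$, and let $K<G$ be the image of $\operatorname{SO}(n)$. Let $\Gamma<G$ be a lattice, and normalize Haar measure so that $\Gamma\backslash G$ has measure $1$. Put
\[
X=\R P^{n-1},\qquad Y=(\R^n\setminus\{0\})/\{\pm1\}.
\]
Let $m$ be the $K$-invariant probability measure on $X$. We write $[y]\in X$ for the line through $y\in Y$, and $\hat x\in Y$ for the unit vector on $x\in X$. Define $c$ and $J$ by
\[
g\hat x=e^{c(g,x)}\widehat{gx},\qquad J_g(x)=e^{-nc(g,x)}.
\]
Since $G$ preserves Lebesgue measure on $Y$, we have $m(gE)=\int_EJ_g\,dm$, and $\Gamma\curvearrowright Y$ is the Maharam extension of $\Gamma\curvearrowright X$.

Let $y_0=\pm e_1$ and $x_0=[y_0]$, with stabilizers $L$ and $S$ respectively. The group $L$ is normal in $S$, and $S$ contains the elements
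\[
a_s=\operatorname{diag}(e^s,e^{-s/(n-1)},\dots,e^{-s/(n-1)}).
\]
Finally, let $A=L^\infty(X,m)$, $M=A\rtimes\Gamma$ and $\varphi=m\circ E_A$.
\end{notation}

The group $L$ contains $\operatorname{SL}_{n-1}(\R)\ltimes\R^{n-1}$ with index at most two, so it has property (T) \cite[\S1.4]{BHV08}. This is the only place where we need $n\geq4$. By Moore's theorem, $\Gamma\curvearrowright Y=G/L$ is ergodic \cite[\S2.2]{Zim84}. The action on $X$ is essentially free, so $M$ is a factor of type $\III_1$. Its modular group fixes $A$, and
\begin{equation}\label{eq: modular}
u_\gamma^*\varphi^{1/2}u_\gamma=J_\gamma^{1/2}\varphi^{1/2},\qquad\sigma_t(u_\gamma)=u_\gamma J_\gamma^{it}.
\end{equation}

\begin{thm}\label{thm: T}
In the setting of Notation \ref{not: setup}, $(M,\varphi)$ has modular property (T).
\end{thm}

A single vector generates a separable bimodule, so we fix a nonzero separable $M$-bimodule $\cH$. The representation $\eta\mapsto u_\gamma\eta u_\gamma^*$ is covariant for the left action of $A$. By ergodicity that action has constant multiplicity. We may therefore write $\cH=L^2(X,m;\cE)$, with $A$ acting on the left by multiplication and
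\begin{equation}\label{eq: cocycle}
(u_\gamma^*\eta u_\gamma)(x)=J_\gamma(x)^{1/2}\,b(\gamma,x)^{-1}\eta(\gamma x)
\end{equation}
for a measurable cocycle $b$ with values in the unitary group of $\cE$.

Let $\cK$ be the Hilbert space of measurable maps $\Phi\colon G\to\cE$ such that
\[
\Phi(\gamma g)=b(\gamma,gx_0)\Phi(g),\qquad\|\Phi\|^2=\int_{\Gamma\backslash G}\|\Phi(g)\|^2\,dg<\infty.
\]
Right translation is a continuous unitary representation $\rho$ of $S$ on $\cK$. Let $\cK_0$ be the space of $L$-invariant vectors. Through $g\mapsto gy_0$, we view its elements as maps $\Xi\colon Y\to\cE$ satisfying
\[
\Xi(\gamma y)=b(\gamma,[y])\Xi(y).
\]
Ergodicity of $\Gamma\curvearrowright Y$ gives
\begin{equation}\label{eq: constant}
\ip{\Xi(y),\Xi'(y)}=\ip{\Xi,\Xi'}\quad\text{for a.e. }y\qquad(\Xi,\Xi'\in\cK_0).
\end{equation}
The space $\cK_0$ is $S$-invariant, and $(\rho(a_s)\Xi)(y)=\Xi(e^sy)$. Define a self-adjoint operator $T$ on $\cK_0$ by $\rho(a_s)=e^{insT}$.

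So far we have not used the right action of $A$. It commutes with the left action, so $(\eta f)(x)=r_x(f)\eta(x)$ for a measurable field of unital representations $r_x$ of $C(X)$ on $\cE$. These satisfy
\begin{equation}\label{eq: covariance}
b(\gamma,x)r_x(f)=r_{\gamma x}(f\circ\gamma^{-1})b(\gamma,x).
\end{equation}

\begin{lem}\label{lem: central}
For $\Xi\in\cK_0$ and $f\in C(X)$, we have $r_{[y]}(f)\Xi(y)=f([y])\Xi(y)$ for a.e.\ $y$.
\end{lem}

\begin{proof}
Assume that $\|\Xi\|=1$. By \eqref{eq: constant}, the formula $\nu_y(f)=\ip{r_{[y]}(f)\Xi(y),\Xi(y)}$ defines a probability measure on $X$. By \eqref{eq: covariance}, $\nu_{\gamma y}=\gamma_*\nu_y$. Hence
\[
\nu=\int_{\Gamma\backslash G}(g^{-1})_*\nu_{gy_0}\,dg
\]
is a well-defined probability measure. The substitution $g\mapsto gl$ shows that it is $L$-invariant.

For $j\geq2$, the group $L$ contains the map $v\mapsto v+v_je_1$. Its iterates send every point $[v]$ with $v_j\neq0$ towards $x_0$. By Poincar\'e recurrence, $\nu\{[v]:v_j\neq0\}=0$. Thus $\nu=\delta_{x_0}$, and so $\nu_y=\delta_{[y]}$ for a.e.\ $y$. Evaluating $\nu_y$ at $|f-f([y])|^2$ finishes the proof.
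\end{proof}

For $\Xi\in\cK_0$ and $f\in C_c(\R)$, put $\Xi*f=\int f(s)\rho(a_s)\Xi\,ds$. These vectors span a dense subspace $\cD\subset\cK_0$ that is invariant under $\rho(a_s)$. Since $\Xi$ is essentially bounded, each element of $\cD$ has a representative that is continuous along almost every ray. We can therefore define
\[
W\colon\cD\to\cH,\qquad(W\Xi)(x)=\Xi(\hat x).
\]

\begin{lem}\label{lem: modular vectors}
The map $W$ is isometric and sends unit vectors to modular vectors.
\end{lem}

\begin{proof}
Let $\Xi,\Xi'\in\cD$. By continuity along rays, \eqref{eq: constant} and Lemma \ref{lem: central} hold at $y=\hat x$ for a.e.\ $x$. Using normality to pass from $C(X)$ to $A$, we obtain
\begin{equation}\label{eq: W}
\ip{fW\Xi,W\Xi'}=m(f)\ip{\Xi,\Xi'},\qquad fW\Xi=(W\Xi)f\qquad(f\in A).
\end{equation}
For $\gamma\neq e$, consider the normal functional $\lambda(f)=\ip{u_\gamma fW\Xi,W\Xi'}$ on $A$. Since both vectors are $A$-central, $\lambda(fh)=\lambda(f\cdot(h\circ\gamma))$ for all $f,h\in A$. So $\lambda$ is supported on the fixed points of $\gamma$, and hence $\lambda=0$. It follows that
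\[
V(z\varphi^{1/2}\otimes\Xi)=zW\Xi\qquad(z\in M,\ \Xi\in\cD)
\]
extends to an isometry of left $M$-modules $V\colon L^2(M)\otimes\cK_0\to\cH$.

Disintegrate $\cK_0$ with respect to $T$. Let $z\in M$ act on the right of $L^2(M)\otimes\cK_0$ by $\sigma_t(z)$ in the fiber over $t$. We claim that $V$ respects the right actions. The vectors $\varphi^{1/2}\otimes\Xi$, $\Xi\in\cD$, generate the left module. It thus suffices to check the claim on these vectors, for $z\in A$ and for $z=u_\gamma$. The first case is \eqref{eq: W}.

For the second, identify $\overline{A\varphi^{1/2}}\otimes\cK_0$ with $L^2(X,m;\cK_0)$. By \eqref{eq: modular}, the vector $u_\gamma^*\cdot(\varphi^{1/2}\otimes\Xi)\cdot u_\gamma$ is the function
\[
x\longmapsto J_\gamma(x)^{1/2+iT}\,\Xi=J_\gamma(x)^{1/2}\rho(a_{-c(\gamma,x)})\Xi.
\]
Approximating $c(\gamma,\cdot)$ uniformly by simple functions, we see that its image under $V$ is
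\[
x\longmapsto J_\gamma(x)^{1/2}\,\Xi(e^{-c(\gamma,x)}\hat x)=J_\gamma(x)^{1/2}\,b(\gamma,x)^{-1}\Xi(\widehat{\gamma x}).
\]
By \eqref{eq: cocycle}, this is $u_\gamma^*(W\Xi)u_\gamma$, which proves the claim.

Finally, let $\Xi\in\cD$ be a unit vector, with spectral measure $\mu$ for $T$. Its cyclic subspace is $L^2(\R,\mu)$, with $\Xi$ corresponding to $1$. So $V$ restricts to a bimodule isometry $L^2_\mu(M)\to\cH$ that sends the constant function $\varphi^{1/2}$ to $W\Xi$.
\end{proof}

We now pass in the other direction, from $\cH$ to $\cK$. Fix $\xi\in\cH$. For a real-valued $\chi\in C_c(G)$, put
\[
\Phi_\chi(g)=\sum_{\gamma\in\Gamma}\chi(\gamma g)\,b(\gamma,gx_0)^{-1}\xi(\gamma gx_0),\qquad\overline\chi(\Gamma g)=\sum_{\gamma\in\Gamma}\chi(\gamma g).
\]
The cocycle identity shows that $\Phi_\chi$ has the equivariance required in $\cK$. Right translation of $\Phi_\chi$ by $p\in S$ gives $\Phi_{\chi(\,\cdot\,p)}$.

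\begin{lem}\label{lem: induction}
We have $\Phi_\chi\in\cK$. Let $\Sigma$ be a set of real-valued functions in $C_c(G)$ that is compact in the uniform norm and has a common compact support. For every $\eta>0$ there is $(F,\delta)$, independent of $\cH$, such that
\[
\bigl|\,\|\Phi_\chi\|-\|\overline\chi\|_{L^2(\Gamma\backslash G)}\bigr|<\eta\qquad(\chi\in\Sigma)
\]
whenever $\xi$ is $(F,\delta)$-trivial.
\end{lem}

\begin{proof}
Every function in $C_c(G)$ is dominated by a left $K$-invariant one. Its pushforward under $g\mapsto gx_0$ therefore has bounded density with respect to $m$. Let $h_\gamma\in A$ be the density obtained from $\chi(g)\chi(\gamma g)\,dg$. Only finitely many $h_\gamma$ are nonzero. Unfolding the integral and using \eqref{eq: cocycle} gives
\begin{equation}\label{eq: unfold}
\|\Phi_\chi\|^2=\sum_\gamma\ip{h_\gamma J_\gamma^{-1/2}u_\gamma^*\,\xi\,u_\gamma,\xi}.
\end{equation}
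In particular, $\|\Phi_\chi\|\leq C_0\|\chi\|_\infty\|\xi\|$, where $C_0$ depends only on a compact set containing the support of $\chi$.

The right side of \eqref{eq: unfold} is a finite sum of coefficients of $\xi$. By \eqref{eq: modular}, its value for $\varphi^{1/2}\in L^2(M)$ is $\sum_\gamma m(h_\gamma)=\|\overline\chi\|^2$. This proves the lemma for finite $\Sigma$. The general case follows by choosing a finite net in $\Sigma$ and using the bound above.
\end{proof}

\begin{remark}
Definition \ref{def: T} controls only finitely many coefficients, so we have no uniform integrability for $x\mapsto\|\xi(x)\|^2$. This is why we induce with compactly supported functions rather than with a fundamental domain.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm: T}]
By property (T), there are a compact set $C\subset L$ and $\kappa>0$ with the following property. In any unitary representation $\rho$ of $L$, the distance from a vector $\Phi$ to the invariant vectors is at most $\kappa^{-1}\sup_{l\in C}\|\rho(l)\Phi-\Phi\|$.

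Fix a small $\eta>0$. There is a nonnegative, left $K$-invariant $\chi\in C_c(G)$ with integral $1$ such that $\|\overline\chi-1\|<\eta$. Indeed, start with any nonnegative, left $K$-invariant $\chi_0\in C_c(G)$ of integral $1$. The projection of $\overline{\chi_0}$ onto the $G$-invariant vectors of $L^2(\Gamma\backslash G)$ is $1$, and it lies in the closed convex hull of the orbit of $\overline{\chi_0}$. So we may take $\chi$ to be a convex combination of right translates of $\chi_0$.

Apply Lemma \ref{lem: induction} to $\chi$ and the functions $\chi(\,\cdot\,l)-\chi$, $l\in C$. We obtain $(F,\delta)$, with $\delta\leq\eta$, such that every $(F,\delta)$-trivial $\xi$ satisfies
\[
\|\Phi_\chi\|>1-\eta,\qquad\sup_{l\in C}\|\rho(l)\Phi_\chi-\Phi_\chi\|\leq3\eta.
\]
The projection $\Xi$ of $\Phi_\chi$ onto $\cK_0$ then has $\|\Xi\|\geq1-\eta-3\eta/\kappa$.

The pushforward of $\chi(g)\,dg$ under $g\mapsto gy_0$ is $K$-invariant. In the coordinates $y=e^s\hat x$, it equals $f(s)\,ds\,dm(x)$ for a probability density $f\in C_c(\R)$. Put $\zeta=W(\Xi*f)$. Then $\|\zeta\|\leq\|\Xi\|$, and unfolding gives
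\[
\|\Xi\|^2=\ip{\Xi,\Phi_\chi}=\int_G\chi(g)\ip{\Xi(gy_0),\xi(gx_0)}\,dg=\ip{\zeta,\xi}.
\]
Therefore
\[
\|\zeta-\xi\|^2\leq\|\xi\|^2-\|\Xi\|^2\leq1+\eta-(1-\eta-3\eta/\kappa)^2.
\]
By Lemma \ref{lem: modular vectors}, $\zeta/\|\zeta\|$ is a modular vector. Its distance from $\xi$ tends to $0$ with $\eta$, uniformly in $\cH$ and $\xi$.
\end{proof}

The next proposition completes the proof of Theorem \ref{main: examples}. It approximates $m$ by atomic conformal measures, as in the Patterson--Sullivan construction.

\begin{prop}
If $\Gamma=\PSL_n(\Z)$, then $M$ has the QWEP.
\end{prop}

\begin{proof}
The group $\Gamma$ acts transitively on the set $X_0\subset X$ of rational points, with a residually finite stabilizer $\Lambda$. Hence
\[
B=\ell^\infty(X_0)\rtimes\Gamma\cong\mathbb B(\ell^2(X_0))\mathbin{\overline\otimes}L(\Lambda)
\]
has the QWEP. For $s>1$, let $m_s$ be the probability measure on $X_0$ proportional to $\sum_{v\in\Z^n\setminus\{0\}}|v|^{-ns}\delta_{[v]}$. For primitive $v$, the mass of $[v]$ is proportional to $|v|^{-ns}$. Thus $m_s(\gamma x)=J_\gamma(x)^sm_s(x)$. The associated state $\varphi_s$ on $B$ satisfies $\sigma_t^{\varphi_s}(u_\gamma)=u_\gamma J_\gamma^{ist}$.

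For Lipschitz $f$ on $X$, the sum $\sum_v|v|^{-ns}f([v])$ differs from $\int_{|v|\geq1}|v|^{-ns}f([v])\,dv$ by a quantity that stays bounded as $s\downarrow1$. The integral is a fixed positive multiple of $m(f)/(s-1)$. So $m_s\to m$ weakly.

Choose $s_k\downarrow1$. For $z$ in the algebraic crossed product $C(X)\rtimes_{\mathrm{alg}}\Gamma$, the norms $\|\sigma^{\varphi_{s_k}}_{\pm i/2}(z)\|$ are bounded in $k$. So $z$ defines an element of the Ocneanu ultraproduct of the $(B,\varphi_{s_k})$. This map carries $\varphi$ to the ultraproduct state. By (U1) and \eqref{eq: modular}, it also intertwines the modular groups. It therefore extends to an embedding of $M$ with expectation. The QWEP passes to Ocneanu ultraproducts and to subalgebras with expectation (see \cite{AHW16}).
\end{proof}

\section{Rigid factors and ultrapowers of free Araki--Woods factors}

Throughout this section, $(M,\varphi)$ is a separable $\III_1$ factor with modular property (T), and $\cU$ is a free ultrafilter on $\N$. We fix the pair $(F,\delta)$ given by Definition \ref{def: T} for $\varepsilon=1$.

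\begin{thm}\label{thm: no embedding}
Let $(N,\psi)$ be a free Araki--Woods factor of type $\III_1$ with its free quasi-free state. No embedding $(M,\varphi)\to(N^\cU,\psi^\cU)$ has spectral gap.
\end{thm}

We first transfer spectral gap from $L^2$ to $L^1$.

\begin{lem}\label{lem: L1}
Let $\iota\colon(M,\varphi)\to(P,\psi)$ have spectral gap. Let $\omega_k$ be normal states on $P$ such that $\omega_k\circ\iota=\varphi$ and
\[
\|\iota(x)\omega_k-\omega_k\iota(\sigma_i(x))\|\to0\qquad(x\in M_\an).
\]
Then $\|\omega_k-\psi\|\to0$.
\end{lem}

\begin{proof}
We suppress $\iota$. It suffices to show that $\omega_k^{1/2}$ is almost trivial along each free ultrafilter $\cV$ on $\N$. In the notation of (U2), let $\omega=(\omega_k)\in\widehat P_*$, let $\Omega=(\omega_k^{1/2})=\omega^{1/2}$, and let $e$ be the support of $\omega$.

For $x\in M_\an$ we have $x\omega=\omega\sigma_i(x)$, so $(1-e)xe=0$. Since $M_\an$ is self-adjoint, it commutes with $e$. Let $\Delta$ be the modular operator of the faithful state $\omega$ on $e\widehat Pe$. The formula $U(x\varphi^{1/2})=x\Omega$, for $x\in M_\an$, defines an isometry $U\colon L^2(M)\to L^2(e\widehat Pe)$. For $x\in M_\an$ and $z\in e\widehat Pe$, the relation $x\omega=\omega\sigma_i(x)$ gives
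\[
\ip{\Delta^{1/2}\sigma_i(x)\Omega,\Delta^{1/2}z\Omega}=\ip{\Omega\sigma_i(x),\Omega z}=\ip{x\Omega,z\Omega}.
\]
The vectors $z\Omega$ form a core for $\Delta^{1/2}$. So $\sigma_i(x)\Omega$ lies in the domain of $\Delta$, and $\Delta\sigma_i(x)\Omega=x\Omega$. In other words, $\Delta U=U\Delta_\varphi$ on $M_\an\varphi^{1/2}$, which is a core for $\Delta_\varphi$.

It follows that $U$ intertwines the resolvents, and hence the square roots, of these operators. Thus $\Omega y=U(\varphi^{1/2}y)$ for $y\in M_\an$, and
\[
\lim_{k\to\cV}\ip{x\omega_k^{1/2}y,\omega_k^{1/2}}=\ip{\Omega y,x^*\Omega}=\ip{x\varphi^{1/2}y,\varphi^{1/2}}\qquad(x,y\in M_\an).
\]
This extends to all $x,y\in M$, because $|\ip{x\omega_k^{1/2}y,\omega_k^{1/2}}|\leq\|x^*\|_\varphi\|y^*\|_\varphi$ for every $k$.
\end{proof}

\begin{prop}\label{prop: local}
Let $\iota_1,\iota_2\colon(M,\varphi)\to(P,\psi)$ be embeddings with spectral gap. If ${}_{\iota_1}L^2(P)_{\iota_2}$ contains an $(F,\delta)$-trivial vector, then there are $t\in\R$ and a unitary $w\in P_\psi$ such that
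\[
\iota_1(x)w=w\,\iota_2(\sigma_t(x))\qquad(x\in M).
\]
\end{prop}

\begin{proof}
There is a bimodule isometry $V\colon L^2_\mu(M)\to{}_{\iota_1}L^2(P)_{\iota_2}$. Composing $\iota_2$ with a modular automorphism translates $\mu$. So we may assume that either $0$ is an atom of $\mu$, or $\mu$ has no atoms and $0$ lies in its support.

Let $f_k\in L^2(\mu)$ be any unit vectors supported in $[-1/k,1/k]$, and put $\xi_k=V(f_k\varphi^{1/2})$. Then $(\xi_k\xi_k^*)\circ\iota_1=\varphi=(\xi_k^*\xi_k)\circ\iota_2$. Moreover, for $x\in M_\an$,
\begin{equation}\label{eq: intertwine}
\|\iota_1(x)\xi_k-\xi_k\iota_2(\sigma_{i/2}(x))\|\to0.
\end{equation}
Taking adjoints gives $\|\iota_2(\sigma_{i/2}(x))\xi_k^*-\xi_k^*\iota_1(\sigma_i(x))\|\to0$. Multiplying these relations, we see that Lemma \ref{lem: L1} applies to $\xi_k\xi_k^*$ with $\iota_1$ and to $\xi_k^*\xi_k$ with $\iota_2$. Hence
\begin{equation}\label{eq: marginals}
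\|\xi_k\xi_k^*-\psi\|\to0,\qquad\|\xi_k^*\xi_k-\psi\|\to0.
\end{equation}

\textbf{Case 1:} $\mu$ has no atoms. Choose orthonormal $f_k,g_k$ supported in $[-1/k,1/k]$, and let $\xi_k,\eta_k$ be the corresponding vectors. Then \eqref{eq: marginals} also holds for $\eta_k$ and for $(\xi_k+i^j\eta_k)/\sqrt2$, $j=0,1,2,3$. By polarization, $\|\xi_k\eta_k^*\|_1\to0$. On the other hand, the Powers--St{\o}rmer inequality shows that $|\xi_k|$ and $|\eta_k|$ converge to $\psi^{1/2}$. Thus
\[
\|\xi_k\eta_k^*\|_1=\bigl\||\xi_k|\,|\eta_k|\bigr\|_1\geq\ip{|\xi_k|,|\eta_k|}\to1.
\]
So this case does not occur.

\textbf{Case 2:} $0$ is an atom. Take each $f_k$ to be the normalized indicator of $\{0\}$. Then $\xi=\xi_k$ is constant, and $\xi\xi^*=\xi^*\xi=\psi$. Its polar decomposition is $\xi=w\psi^{1/2}=\psi^{1/2}w$ with $w\in P_\psi$ unitary. By \eqref{eq: intertwine}, for $x\in M_\an$,
\[
\iota_1(x)w\psi^{1/2}=w\psi^{1/2}\iota_2(\sigma_{i/2}(x))=w\,\iota_2(x)\psi^{1/2}.
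\]
Since $\psi^{1/2}$ is separating, this proves the proposition.
\end{proof}

From now on $(N,\psi)$ is as in Theorem \ref{thm: no embedding}. Let $N_1=N$ and let $N_2$ be a second copy of $N$. Put
\[
P=N_1*N_2,\qquad\widetilde P=P*L(\Z).
\]
We write $\psi$ for the free product states and for their ultrapowers.

\begin{lem}\label{lem: existential}
The inclusions of $N_1$ in $P$ and in $\widetilde P$ are existential.
\end{lem}

\begin{proof}
Free Araki--Woods factors of type $\III_1$ have trivial bicentralizer \cite{Hou09}. For a separable $\III_1$ factor with trivial bicentralizer and any faithful normal state, the inclusion into its free square is existential \cite{HM25}; see also \cite{HI15}. Applying this to $N$ and to the free Araki--Woods factor $N*N$, we find that $N\subset N^{*4}$ is existential.

The centralizer of $\psi^\cU$ in $N^\cU$ is a $\II_1$ factor \cite[Proposition 4.24]{AH14}. Using the third free copy of $N$, we obtain a Haar unitary in the centralizer of $(N^{*4})^\cU$ that is free from $P$. Hence $\widetilde P$ embeds in $(N^{*4})^\cU$ over $P$. The lemma follows from (U5).
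\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: no embedding}]
Suppose that $\iota\colon M\to N_1^\cU$ has spectral gap. By Lemma \ref{lem: existential}, (U5) and Lemma \ref{lem: gap}, it also has spectral gap as an embedding into $P^\cU$ and into $\widetilde P^\cU$.

\textbf{Step 1: conjugating between the two free copies.} Write $N=\Gamma(H_\R,U_t)''$, so that $P=\Gamma(H_\R\oplus H_\R,U_t\oplus U_t)''$. The rotations of $H_\R\oplus H_\R$ induce $\psi$-preserving automorphisms $\alpha_s$ of $P$ \cite{Shl97}. They satisfy $\alpha_0=\operatorname{id}$ and $\alpha_{\pi/2}(N_1)=N_2$, and each map $s\mapsto\alpha_s(z)$ is $\|\cdot\|_\psi$-continuous.

For $x\in F$, choose a sequence $(x_k)$ in $N_1$ representing $\iota(x)$. For $s\in[0,\pi/2]$, define
\[
d_k(s)=\inf_{\substack{t\in\R\\ w\in S_1(P)}}\ \max_{x,y\in F}\Bigl|\ip{\alpha_s(x_k)\,w\psi^{1/2}\,\sigma_t^\psi(y_k),w\psi^{1/2}}-\ip{x\varphi^{1/2}y,\varphi^{1/2}}\Bigr|.
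\]
Each $d_k$ is continuous, because $\|zw\|_\psi\leq\|z\|_\psi$ for $w\in S_1(P)$. Taking $t=0$ and $w=1$ shows that $\lim_\cU d_k(0)=0$.

Let $(s_k)$ be any sequence with $\lim_\cU d_k(s_k)<\delta$. Choose $t_k$ and $w_k$ that attain the infimum up to $1/k$. The sequence $(t_k)$ may be unbounded, but $(\alpha_{s_k})$ and $(\sigma^\psi_{t_k})$ still define $\psi$-preserving automorphisms of $P^\cU$. Their compositions with $\iota$ have spectral gap. By (U2) and (U3), $(w_k\psi^{1/2})$ is an $(F,\delta)$-trivial vector in the corresponding bimodule $L^2(P^\cU)$. Proposition \ref{prop: local} and (U1) now give $t\in\R$ and a unitary $v\in(P^\cU)_\psi$ such that
\begin{equation}\label{eq: conjugacy}
(\alpha_{s_k})(\iota(x))\,v=v\,(\sigma^\psi_{t_k+t})(\iota(x))\qquad(x\in M).
\end{equation}
For these two embeddings, $v\psi^{1/2}$ has exactly the coefficients of $\varphi^{1/2}$. By (U3), $v$ is represented by a sequence in $S_1(P)$. We conclude that
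\begin{equation}\label{eq: jump}
\lim_\cU d_k(s_k)<\delta\quad\Longrightarrow\quad\lim_\cU d_k(s_k)=0.
\end{equation}

If $\lim_\cU d_k(\pi/2)\geq\delta$, the intermediate value theorem gives $s_k$ with $d_k(s_k)=\delta/2$ for all $k$ in a set belonging to $\cU$. This contradicts \eqref{eq: jump}. So \eqref{eq: conjugacy} holds with $s_k=\pi/2$. We rewrite it as
\[
\theta_2(x)v=v\,\theta_1(x),\qquad\theta_j(M)\subset N_j^\cU,\qquad v\in P^\cU.
\]
Here $\theta_1=(\sigma^\psi_{t_k+t})\circ\iota$ has spectral gap in $\widetilde P^\cU$, since the modular automorphisms extend to $\widetilde P$.

\textbf{Step 2: a second conjugating unitary.} Let $u$ be the canonical generator of $L(\Z)\subset\widetilde P$. The algebras $uN_1u^*$ and $N_2$ are free and globally invariant under $\sigma^\psi$. So there is an embedding $\pi\colon P\to\widetilde P$ equal to $\operatorname{Ad}u$ on $N_1$ and to the identity on $N_2$. Applying $\pi^\cU$ to the relation from Step 1 gives
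\[
\theta_2(x)\,\pi^\cU(v)u=\pi^\cU(v)u\,\theta_1(x)\qquad(x\in M).
\]
Hence the unitary $z=v^*\pi^\cU(v)u$ commutes with $\theta_1(M)$. By Lemma \ref{lem: gap}(2), $z$ is a scalar.

Let $\beta$ be the $\psi$-preserving automorphism of $\widetilde P$ that fixes $P$ pointwise and sends $u$ to $-u$. It also fixes $\pi(P)$ pointwise. Therefore $\beta^\cU(z)=-z$, which is impossible for a nonzero scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main: ee} and Corollary \ref{main: cor}]
Let $E\colon Q\to M$ be the expectation. Suppose that $Q$ is elementarily equivalent to a free Araki--Woods factor $N$ of type $\III_1$. By (U4), there is an elementary embedding $(Q,\varphi\circ E)\to(N^\cU,\psi^\cU)$. By Theorem \ref{main: gap}(2) and Lemma \ref{lem: gap}(1), its restriction to $M$ has spectral gap. This contradicts Theorem \ref{thm: no embedding}.

The corollary follows from Theorems \ref{main: examples}, \ref{main: gap} and \ref{main: ee} with $Q=M$. Free Araki--Woods factors of other types are excluded by (U4).
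\end{proof}

\section{A remark on handle constructions}\label{sec: handles}

In \cite[Proposition 5.1]{GJKP26}, one starts with a full $\III_1$ factor $M_0$, puts $M_1=M_0*L(\Z)$, and attaches $3$-handles to obtain a full $\III_1$ factor $\Theta(M_1)$. The conjecture stated after that proposition holds for rigid inputs.

\begin{prop}
If $M_0$ is a separable $\III_1$ factor with modular property (T), then $\Theta(M_0*L(\Z))$ is not elementarily equivalent to any free Araki--Woods factor.
\end{prop}

\begin{proof}
By Theorem \ref{main: gap}(1), $M_0$ is full, so the construction applies. The inclusion $M_0\subset\Theta(M_1)$ is with expectation. The bimodule $L^2(\Theta(M_1))\ominus L^2(M_0)$ is weakly coarse by \cite[Propositions 2.4 and 2.6, Theorem 3.10]{GJKP26}. Now apply Theorem \ref{main: ee} and (U4).
\end{proof}

The same conclusion is immediate when $M_0$ fails the QWEP. The argument above also applies to the QWEP input $L^\infty(\R P^{n-1})\rtimes\PSL_n(\Z)$. It avoids the difficulty described in \cite[\S5]{GJKP26}, that handles connect only unitaries with a state-preserving expectation, because it makes no use of sequential commutation. For the same reason, it does not decide the conjecture when $M_0$ is itself a free Araki--Woods factor.

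\begin{thebibliography}{CIKE23}

\bibitem[AH14]{AH14} H. Ando and U. Haagerup, \emph{Ultraproducts of von Neumann algebras}, J. Funct. Anal. \textbf{266} (2014).

\bibitem[AHW16]{AHW16} H. Ando, U. Haagerup, and C. Winsl{\o}w, \emph{Ultraproducts, QWEP von Neumann algebras, and the Effros--Mar\'echal topology}, J. Reine Angew. Math. \textbf{715} (2016).

\bibitem[Aru26]{Aru26} J. Arulseelan, \emph{Theories of $\III_1$ factors}, arXiv:2612.21729.

\bibitem[BHV08]{BHV08} B. Bekka, P. de la Harpe, and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[Cha23]{Cha23} S. Chakraborty, \emph{A type $\III_1$ factor with the smallest outer automorphism group}, arXiv:2312.04702.

\bibitem[CIKE23]{CIKE23} I. Chifan, A. Ioana, and S. Kunnawalkam Elayavalli, \emph{An exotic $\II_1$ factor without property Gamma}, Geom. Funct. Anal. \textbf{33} (2023).

\bibitem[Con74]{Con74} A. Connes, \emph{Almost periodic states and factors of type $\III_1$}, J. Funct. Anal. \textbf{16} (1974).

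\bibitem[Con80]{Con80} A. Connes, \emph{A factor of type $\II_1$ with countable fundamental group}, J. Operator Theory \textbf{4} (1980).

\bibitem[CJ85]{CJ85} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. \textbf{17} (1985).

\bibitem[GJKP26]{GJKP26} D. Gao, D. Jekel, S. Kunnawalkam Elayavalli, and G. Patchell, \emph{Exotic full factors via weakly coarse bimodules}, arXiv:2602.00930.

\bibitem[GKP25]{GKP25} D. Gao, S. Kunnawalkam Elayavalli, and G. Patchell, \emph{3-handle construction on $\II_1$ factors}, preprint, 2025.

\bibitem[GH22]{GH22} I. Goldbring and C. Houdayer, \emph{Existentially closed $W^*$-probability spaces}, Math. Z. \textbf{301} (2022).

\bibitem[Haa87]{Haa87} U. Haagerup, \emph{Connes' bicentralizer problem and uniqueness of the injective factor of type $\III_1$}, Acta Math. \textbf{158} (1987).

\bibitem[Hou09]{Hou09} C. Houdayer, \emph{Free Araki--Woods factors and Connes' bicentralizer problem}, Proc. Amer. Math. Soc. \textbf{137} (2009).

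\bibitem[HI15]{HI15} C. Houdayer and Y. Isono, \emph{Free independence in ultraproduct von Neumann algebras and applications}, J. Lond. Math. Soc. \textbf{92} (2015).

\bibitem[HM25]{HM25} C. Houdayer and A. Marrakchi, \emph{Selfless $W^*$-probability spaces and Connes' bicentralizer problem}, preprint, 2025.

\bibitem[IS13]{IS13} A. Ioana and Y. Shalom, \emph{Rigidity for equivalence relations on homogeneous spaces}, Groups Geom. Dyn. \textbf{7} (2013).

\bibitem[Mar19]{Mar19} A. Marrakchi, \emph{Spectral gap characterization of full type $\III$ factors}, J. Reine Angew. Math. \textbf{753} (2019).

\bibitem[Oza16]{Oza16} N. Ozawa, \emph{A remark on fullness of some group measure space von Neumann algebras}, Compos. Math. \textbf{152} (2016).

\bibitem[Pet26]{Pet26} J. Peterson, \emph{On ultraproduct approximations and property (T) factors}, arXiv:2605.16669.

\bibitem[PS02]{PS02} G. Pisier and D. Shlyakhtenko, \emph{Grothendieck's theorem for operator spaces}, Invent. Math. \textbf{150} (2002).

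\bibitem[PV11]{PV11} S. Popa and S. Vaes, \emph{Cocycle and orbit superrigidity for lattices in $\operatorname{SL}(n,\R)$ acting on homogeneous spaces}, in Geometry, rigidity, and group actions, University of Chicago Press, 2011; arXiv:0810.3630.

\bibitem[Ray02]{Ray02} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces}, J. Operator Theory \textbf{48} (2002).

\bibitem[Shl97]{Shl97} D. Shlyakhtenko, \emph{Free quasi-free states}, Pacific J. Math. \textbf{177} (1997).

\bibitem[Tan23]{Tan23} H. Tan, \emph{Spectral gap characterizations of property (T) for $\II_1$ factors}, Int. Math. Res. Not. (2023).

\bibitem[Zim84]{Zim84} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
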